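\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Real}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}
\title{The Kinetic Equation of the Toda Lattice in a Weak Heat Bath}
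\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple each of the $N$ particles of the periodic Toda lattice to a Langevin bath of strength $\varepsilon$, and let $N\to\infty$ and $\varepsilon\to0$ at any relative rate. We prove that, on the time scale $1/\varepsilon$, the lattice moves through generalized Gibbs ensembles according to an explicit nonlinear parabolic equation for the density of states. We solve this equation globally and show that it leads to thermal equilibrium.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

By the work of Flaschka \cite{Fla} and Moser \cite{Mo}, the Toda lattice is an isospectral flow of Jacobi matrices. Cantero--Simon \cite{CS} trace the Poisson commutation of the eigenvalues, and the form of Liouville measure in spectral variables, back to brackets of orthogonal polynomials. Our subject is the fate of these conserved quantities when the lattice is large and its integrability is slightly broken.

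For $j\in\bbZ/N\bbZ$, let $b_j$ be the momenta, $r_j$ the stretches, and $a_j=e^{-r_j/2}$. With independent Brownian motions $W_j$, consider
\begin{equation}\label{sde}
dr_j=(b_{j+1}-b_j)\,dt,\qquad
db_j=(a_{j-1}^2-a_j^2)\,dt-\varepsilon b_j\,dt+\sqrt{2\varepsilon}\,dW_j .
\end{equation}
We have scaled the temperature of the bath to $1$. Let $J$ be the periodic Jacobi matrix with parameters $a_j,b_j$, and $\nu^N$ its normalized eigenvalue counting measure. The quantity $\ell^N=-N^{-1}\sum\log a_j$ is conserved. If $\varepsilon=0$, so is $\nu^N$, and every generalized Gibbs ensemble (GGE)
\begin{equation}\label{gge}
Z_N^{-1}e^{-\Tr V(J)}\prod_j a_j^{2P}\,dr_j\,db_j
\end{equation}
is invariant.

The physics of weak integrability breaking rests on the hypothesis that the perturbed system stays in a GGE whose parameters drift by a closed equation; see \cite{LLR,GK} and the review \cite{BDV}. The averaging theorem of Kuksin--Piatnitski \cite{KP} and its successors concern a fixed volume, where one averages over Liouville tori. The rigorous large volume theory of the Toda lattice, including Aggarwal's effective velocities \cite{Agg} and the hydrodynamic limit of Aggarwal--Nicoletti \cite{AN}, concerns $\varepsilon=0$. We will prove the hypothesis for \eqref{sde} and find the equation.

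Write $\jx=(1+x^2)^{1/2}$, $U\chi(z)=\int\log|z-y|\,\chi(dy)$, and $f[x,y]=(f(x)-f(y))/(x-y)$. We use one symbol for a measure and its density. To a probability measure $\nu$ and a real number $\ell$ we attach the Lyapunov exponent
\begin{equation}\label{gam}
\gamma=\ell+U\nu
\end{equation}
and the equation
\begin{equation}\label{vel}
\int(\ell+\log|x-y|)\,(v(x)-v(y))\,d\nu(y)=\int(x-y)\,d\nu(y),\qquad \int v\,d\nu=0 .
\end{equation}
Here $v/2$ is the effective velocity of generalized hydrodynamics \cite{Doy,Sp2}, in lattice units.

A \emph{regular state} is a smooth function $n>0$ on $\bbR$ with
\begin{equation}\label{reg}
n\le Ce^{-cx^2},\qquad |n^{(k)}|\le C_k\jx^k\,n\quad(k\ge1).
\end{equation}
We will see that it determines a unique pair $(\nu,\ell)$ with $\nu=n\gamma$, that $\gamma>0$, and that \eqref{vel} has a unique solution. Let $\sG^N_n$ be the measure \eqref{gge} with
\begin{equation}\label{tba}
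V=-\log n+Un,\qquad 2P=\int n\,dx .
\end{equation}
Thermal equilibrium at any temperature and pressure is of this form (Section~\ref{s9}). The kinetic equation, in which $\ell$ is constant, is
\begin{equation}\label{kin}
\partial_\tau\nu=\partial_x\bigl[\,wn'-w'n+(x-v)\nu\,\bigr],\qquad n=\frac{\nu}{\gamma},\quad w=\gamma^2v' .
\end{equation}

\begin{theorem}\label{T1}
For each regular state $n_0$, \eqref{kin} has a solution for all $\tau\ge0$ which is $C^1$ in $\tau$ with values in Schwartz space. Each $n_\tau$ is a regular state, and the constants in \eqref{reg} are locally uniform in $\tau$.
\end{theorem}

In our main result, $H$ denotes relative entropy.

\begin{theorem}\label{T2}
Let $\varepsilon_N>0$ be any sequence tending to $0$, and let $\sP^N_\tau$ be the law of \eqref{sde} at time $\tau/\varepsilon_N$. Suppose that $H(\sP_0^N\,|\,\sG^N_{n_0})=o(N)$ for a regular state $n_0$. Then, for every $\tau\ge0$,
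\begin{equation}\label{main}
H(\sP^N_\tau\,|\,\sG^N_{n_\tau})=o(N),
\end{equation}
and $\nu^N\to\nu_\tau$ weakly, in probability under $\sP^N_\tau$. As $\tau\to\infty$, $\nu_\tau$ converges in Schwartz space to the thermal density of states with temperature $1$ and the given $\ell$.
\end{theorem}

\begin{remarks}
1. Nothing is assumed small except $\varepsilon$. The theorem also shows that the solution in Theorem~\ref{T1} is unique.

2. A lattice that starts in equilibrium at a temperature other than $1$ leaves the family of thermal states at once; see Section~\ref{s9}.

3. We do not treat Hamiltonian perturbations, macroscopically inhomogeneous data, or initial laws far from every GGE.
\end{remarks}

It is not obvious that an explicit equation should exist, and we have not found \eqref{kin} in the literature. Let $\cL=\sum_j(\partial_{b_j}^2-b_j\partial_{b_j})$, and let $\mu_j$ be the spectral measure of $J$ at site $j$. Second order perturbation theory gives
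\begin{equation}\label{ito}
\cL\Tr f(J)=\sum_j\iint\Lambda f\,d\mu_j\,d\mu_j,\qquad
\Lambda f=f'[x,y]-\tfrac12\bigl(yf'(x)+xf'(y)\bigr).
\end{equation}
So the bath sees fourth moments of eigenvectors. The next theorem expresses these through the density of states alone.

\begin{theorem}\label{T3}
Consider a law on solutions of the Toda lattice on $\bbZ$ which is invariant and ergodic under the group of space-time shifts, with $\E(b_0^2+a_0^2+|r_0|)<\infty$. Put $\nu=\E\mu_0$ and $\ell=-\E\log a_0$, and define $v$ by $v\,d\nu=\E[(x-b_0)\,d\mu_0]$. Then \eqref{vel} holds $\nu$-a.e., and $\E[\mu_0\otimes\mu_0]$ equals
\begin{equation}\label{sig}
\begin{gathered}
d\sigma=v[x,y]\,d\nu(x)\,d\nu(y)+D(x)\,d\nu(x)\,\delta_x(dy),\\
D(x)=1-\int v[x,y]\,d\nu(y).
\end{gathered}
\end{equation}
\end{theorem}

The diagonal weight $D$ is the mean inverse participation ratio of the eigenvectors. For regular states it equals $\gamma v'$. For GGEs, \eqref{vel} is the collision rate formula obtained by Spohn \cite{Sp2}.

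Theorem~\ref{T3} is proved in Section~\ref{s2}, where \eqref{sig} appears as a Bezoutian. Section~\ref{s3} studies regular states. In Section~\ref{s4}, we read off the entropy of a state from the Jacobian in \cite{CS}. Section~\ref{s5} proves Theorem~\ref{T1}. Sections~\ref{s6} and \ref{s7} prove \eqref{main} by the relative entropy method of Yau \cite{Yau,OVY}. That method normally needs a classification of stationary states, and Theorem~\ref{T3} takes its place. Sections~\ref{s8} and \ref{s9} treat $\tau\to\infty$ and thermal initial data.

\section{Green's Functions in Stationary States}\label{s2}

Here we prove Theorem~\ref{T3}. For nonreal $z$, set
\begin{equation}\label{gh}
g(z)=\int\frac{d\nu(y)}{z-y},\qquad h(z)=1+\int\frac{v(y)\,d\nu(y)}{z-y}.
\end{equation}

By Carleman's condition, $J$ is a.s.\ essentially self-adjoint. Let $G=(z-J)^{-1}$. On each spatially ergodic component, the Weyl solutions $\psi^\pm$ decay at $\pm\infty$ at a positive exponential rate, given by the Thouless formula \cite{CL}. The Toda equations are the compatibility condition of $J\psi=z\psi$ and
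\begin{equation}\label{zc}
\dot Y_j=\begin{pmatrix}\frac12(z-b_j)&-1\\ a_j^2&-\frac12(z-b_j)\end{pmatrix}Y_j,\qquad
Y_j=\binom{\psi_j}{a_j\psi_{j+1}} .
\end{equation}
Thus $Y_j(t)=T_{j,t}(z)Y_0(0)$, where the cocycle $T$ is entire in $z$, has determinant $1$, and has $\E\log\|T\|<\infty$. Over a bounded time interval the propagator at site $j$ therefore has norm $e^{o(|j|)}$, so Weyl solutions evolve into Weyl solutions.

Put $m_j^\pm=a_j\psi^\pm_{j+1}/\psi_j^\pm$ and $I_j=1+2a_jG_{j,j+1}$. Then
\begin{equation}\label{ric}
\dot m_j^\pm=a_j^2-(z-b_j)m_j^\pm+(m_j^\pm)^2,\quad
G_{jj}=\frac1{m_j^--m_j^+},\quad I_j=1+2m_j^+G_{jj}.
\end{equation}
The equation $(z-J)G=1$ and \eqref{ric} give
\begin{equation}\label{cons}
(z-b_j)G_{jj}=\tfrac12(I_{j-1}+I_j),\qquad \dot G_{jj}=\tfrac12(I_{j-1}-I_j).
\end{equation}
So $\E G_{00}=g$ and $\E I_0=h$. The spatial averages of $G_{jj}$ and $r_j$ do not depend on time, and hence are constant by ergodicity. All spatially ergodic components thus share $\nu$ and $\ell$, and the decay rate is $\gamma(z)$. By upper semicontinuity, $\gamma\ge0$ on $\bbR$. In particular, $U\nu$ is locally bounded and $\nu$ has no atoms.

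\begin{proposition}\label{P2.1}
For distinct nonreal $z,\zeta$,
\begin{equation}\label{bez}
\E[G_{00}(z)G_{00}(\zeta)]=\frac{g(z)h(\zeta)-h(z)g(\zeta)}{\zeta-z}.
\end{equation}
Consequently, $\E[\mu_0\otimes\mu_0]=\sigma$.
\end{proposition}

\begin{remark}
The proof is a lattice form of Zamolodchikov's factorization argument \cite{Zam}.
\end{remark}

\begin{proof}
Let $A_k=\E[I_0(z)G_{kk}(\zeta)]$ and $B_k=\E[G_{00}(z)I_k(\zeta)]$. Since $\E[G_{00}(z)G_{kk}(\zeta)]$ is constant in time, \eqref{cons} shows that $B_k-A_{k+1}$ is independent of $k$. Averaging over $k$ identifies it as $g(z)h(\zeta)-h(z)g(\zeta)$. By the first identity in \eqref{cons},
\[
(\zeta-z)\,\E[G_{00}(z)G_{00}(\zeta)]=\tfrac12(B_0+B_{-1}-A_1-A_0),
\]
which proves \eqref{bez}. Now write $\zeta-z=(\zeta-y)-(z-x)+(y-x)$. Then \eqref{bez} says that $(y-x)\,\E[\mu_0\otimes\mu_0]$ and $(v(y)-v(x))\,\nu\otimes\nu$ have the same double Stieltjes transform. This determines the measure off the diagonal, and its marginal $\nu$ determines the rest.
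\end{proof}

Whenever $\int v\,d\nu=0$ and $\sigma\ge0$, the function $x-v(x)$ is the conditional mean of $y$ under $\sigma$. So $\|v\|_{L^2(\nu)}\le2\|x\|_{L^2(\nu)}$. Restrict the inequality $\int v[x,y]\,d\nu(y)\le1$ to a set of measure at least $\frac12$ on which $y$ and $v(y)$ are bounded. This yields
\begin{equation}\label{vlin}
|v(x)|\le C\jx\quad\nu\text{-a.e.},
\end{equation}
with $C$ depending only on a bound for $\int x^2d\nu$.

\begin{proposition}\label{P2.2}
Let $u(z)=\Real z-\int y\,d\nu+U(v\nu)(z)$. Then $u=\gamma v$ holds $\nu$-a.e. This is \eqref{vel}.
\end{proposition}

\begin{remark}
We combine a time analog of the Johnson--Moser formula \cite{JM} with subharmonicity of Lyapunov exponents \cite{CrS}, used along every rational direction in space-time.
\end{remark}

\begin{proof}
Let $q(z)=\E[z-b_0-2m_0^+]$, which is twice the mean of $\partial_t\log\psi_0^+$. By \eqref{ric},
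\[
\frac{d}{dt}\bigl(G_{00}\,\partial_zm_0^+\bigr)=-m_0^+G_{00}-\partial_zm_0^+ .
\]
For fixed $z$, all terms are $O(a_0^2)$. Taking expectations gives $q'=h$. Letting $z\to\pm i\infty$, we conclude that $\Real q=u$.

Fix integers $i$ and $s>0$. The limit of $k^{-1}\log|\psi^+_{ki}(2ks)|$ exists by Birkhoff's theorem. It is invariant under all shifts, so it equals its mean, $su-i\gamma$. Since $\psi^+_j\psi_j^-$ is a constant multiple of the stationary field $G_{jj}$, the limit for $\psi^-$ is the negative of this. The stationary frame $(1,m^\pm)^t$ diagonalizes $T$. By Kingman's theorem,
\[
\lim_{k\to\infty}k^{-1}\,\E\log\|T_{ki,2ks}(z)\|=|su(z)-i\gamma(z)|,\qquad z\notin\bbR .
\]
Along powers of $2$, the left side is a decreasing limit of nonnegative subharmonic functions on $\bbC$. So it is subharmonic, and so is its square. Thus $\Delta f^2\ge0$ for $f=u-c\gamma$ and every rational $c$.

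By \eqref{vlin}, $f$ is a difference of locally bounded subharmonic functions. Its radial mollifications converge to it in $H^1_{\rm loc}$, and locally boundedly at every point. Passing to the limit in the Leibniz rule,
\[
\Delta f^2=2|\nabla f|^2\,dA+4\pi(u-c\gamma)(v-c)\,d\nu .
\]
The two terms are mutually singular. Hence, for $\nu$-a.e.\ $x$, we have $(u-c\gamma)(v-c)\ge0$ for all rational $c$. Letting $c$ tend to $v(x)$ from both sides gives $u=\gamma v$.
\end{proof}

This completes the proof of Theorem~\ref{T3}. We call $(\nu,\ell,v)$ \emph{admissible} if $\int x^2d\nu<\infty$, $\gamma\ge0$, $\sigma\ge0$, and \eqref{vel} holds $\nu$-a.e.

\section{Regular States}\label{s3}

We next show that regular states are admissible, and that \eqref{kin} is parabolic and of gradient type. Let $\sH\chi(x)=\mathrm{p.v.}\int\chi(y)(x-y)^{-1}dy=(U\chi)'(x)$. Recall that $\int\chi\,U\chi\le0$ when $\int\chi=0$.

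\begin{lemma}\label{L3.1}
Let $n\not\equiv0$ be continuous, with $0\le n\le C\jx^{-4}$. Then
\[
(\chi,\lambda)\mapsto\Bigl(\chi-n(\lambda+U\chi),\ \int\chi\Bigr)
\]
is invertible on $L^1(\jx dx)\times\bbR$. The inverse is continuous in $n$ for the norm $\sup\jx^4|n|$.
\end{lemma}

\begin{proof}
The map $y\mapsto\jy^{-1}n\log|\cdot-y|$ into $L^1(\jx dx)$ is continuous and vanishes at infinity. So our operator is the identity plus a compact operator, and it depends continuously on $n$. If $(\chi,\lambda)$ is in its kernel, then $\chi\in L^2$ and $\int n(\lambda+U\chi)^2=\int\chi\,U\chi\le0$. Hence $\chi=0$, and then $\lambda=0$.
\end{proof}

If $n$ and the data are Schwartz, so is $\chi$, because $U$ gains a derivative. For a regular state, the data $(0,1)$ give $(\nu,\ell)$ with $\nu=n\gamma$. The function $\gamma$ tends to $+\infty$, so its minimum over the closed upper half-plane is attained at a real point. There, Hopf's lemma gives $0<\partial_{\operatorname{Im}z}\gamma=\pi n\gamma$. Thus $\gamma>0$. Also, $\gamma$ is comparable to $\log(2+|x|)$ and $\gamma^{(k)}=O(\jx^{-k})$ for $k\geq1$. So \eqref{reg} holds for $n$ if and only if it holds for $\nu$.

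When $\nu=n\gamma$ and $\gamma>0$, the data $(nf,0)$ give $\theta=(f+\lambda+U\chi)/\gamma$, which is the unique solution of
\begin{equation}\label{Aop}
\int(\ell+\log|x-y|)(\theta(x)-\theta(y))\,d\nu(y)=f(x)-\int f\,d\nu,\qquad\int\theta\,d\nu=0 .
\end{equation}
For $f=x$, this is $v=u/\gamma$.

\begin{proposition}\label{P3.2}
Fix $\ell$. Let $\nu\in H^1(\bbR)$ be a probability density with finite twentieth moment, $\int x^2d\nu\le A$, and $\gamma\ge1/A$. Then $D=\gamma v'$ and, with constants depending only on $A$,
\begin{equation}\label{ell}
0<c\le D\le1,\qquad 0<v'\le A,\qquad |v|\le\tfrac1{10}|x|+C.
\end{equation}
Moreover, $\beta=-D'-2v'\gamma'$ satisfies
\begin{align}
\|D'\|_p+\|v''\|_p+\|\beta\|_p&\le C(A)\|\nu\|_p, &&p=2,4,\label{Lp}\\
\|D'\|_{H^m}+\|v''\|_{H^m}+\|\beta\|_{H^m}&\le C(A,m,\|\nu\|_{H^{m-1}})\|\nu\|_{H^m}, &&m\ge1.\label{Hm}
\end{align}
\end{proposition}

\begin{proof}
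By interpolation, $\nu=O(\jx^{-6})$, and the $C^{1/4}$ norm of $\nu$ on $[x,x+1]$ is $O(\jx^{-3})$. So Lemma~\ref{L3.1} applies, and $g$ and $h$ are continuous on the closed upper half-plane, with $g=O(1/|z|)$ and $h\to1$. Extend $v$ to that half-plane as $u/\gamma$, and put
\[
\Phi=2\gamma\,\partial_z v=h-vg .
\]
Then $\Phi\to1$ at infinity, and $\bar\partial\Phi=-g\bar\Phi/(2\gamma)$. On $\bbR$, $\Phi$ is real, and comparing its two expressions gives
\begin{equation}\label{hDg}
\Phi=\gamma v'=D,\qquad h=D+vg .
\end{equation}
Extend $\Phi$ to $\bbC$ by reflection. The similarity principle \cite[Ch.~III]{Vek} says that a solution of $|\bar\partial\Phi|\le C|\Phi|$ is locally an analytic function times a continuous nonvanishing one. So each zero has positive index. The index at infinity is $0$, so there are no zeros. Therefore $D>0$ and $v$ increases. Then \eqref{sig} gives $D\le1$, and so $v'\le1/\gamma$.

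The function $\int\log_-|x-y|\,d\nu(y)$ has integral $2$ in $x$. Hence $\{\gamma<10\}$ has Lebesgue measure at most $C(A)$, and
\[
v[x,y]\le\min\bigl(A,\tfrac1{10}+C|x-y|^{-1}\bigr).
\]
This gives the bound on $v$, and $D\ge\frac12$ for $|x|\ge R=R(A)$. For $|x|<R$, apply the Cauchy--Pompeiu formula to $\log\Phi$, using $|g(z)|\le\int|z-y|^{-1}d\nu(y)$:
\begin{align*}
\Bigl|\log\frac{D(x)}{D(R)}\Bigr|&\le\frac{A}{2\pi}\iint\frac{|x-R|\,dA(z)\,d\nu(y)}{|z-x||z-R||z-y|}\\
&\le C\int\bigl(1+\log_-|x-y|+\log_-|R-y|\bigr)d\nu(y).
\end{align*}
The right side is bounded because $\gamma\ge0$. This proves \eqref{ell}.

We have $D=1-[v,\sH]\nu$ and $v''=(D'-v'\gamma')/\gamma$. Calder\'on's theorem \cite{Cal} states that $\|([v,\sH]f)'\|_p\le C_p\|v'\|_\infty\|f\|_p$ for $1<p<\infty$. This gives \eqref{Lp}. Finally,
\[
D^{(m+1)}=-\sum_{i=0}^m\binom mi\bigl([v^{(i)},\sH]\nu^{(m-i)}\bigr)' .
\]
Calderón's theorem handles $i=0$. For $i\ge1$, expand the commutator. The resulting products are bounded in $L^2$ by $C(A+\|v''\|_{H^{m-1}})\|\nu\|_{H^m}$. Induction gives \eqref{Hm}.
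\end{proof}

\begin{proposition}\label{P3.3}
For Schwartz $\nu$ with $\gamma>0$, \eqref{kin} is equivalent to each of
\begin{gather}
\partial_\tau\nu=\bigl(D\nu'+(x-v+\beta)\nu\bigr)',\label{fp}\\
\frac{d}{d\tau}\int f\,d\nu=\iint\Lambda f\,d\sigma,\label{weak}
\end{gather}
where $f$ runs over smooth functions with polynomially bounded derivatives. For a regular state, with $\phi=V-\frac12x^2$,
\begin{equation}\label{grad}
\iint\Lambda f\,d\sigma=\iint f'(x)\phi'(y)\,d\sigma .
\end{equation}
\end{proposition}

\begin{proof}
\eqref{fp} follows from $w=\gamma D$. For \eqref{weak}, let $K=\mathrm{p.v.}\int v[x,y](x-y)^{-1}d\nu(y)$. Differentiating \eqref{sig} shows that $K=D'+v'\gamma'$. By symmetry,
\[
\iint\Lambda f\,d\sigma=\int\bigl(Df''+(2K-x+v)f'\bigr)d\nu,
\]
which is the weak form of \eqref{fp}.

For \eqref{grad}, let $M=\sH n$, so that $nV'=nM-n'$. Recall Tricomi's identity $\sH(a\,\sH b+b\,\sH a)=\sH a\,\sH b-\pi^2ab$. Since $\sH(n\gamma)=\gamma'$ and $\sH(nu)=u'-1$, it gives
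\[
\sH(\eta\,nV')=-\eta''+M\eta'-\pi^2n^2\eta\qquad\text{for }\eta=\gamma\text{ and }\eta=u .
\]
Note that $w=\gamma u'-u\gamma'$ and $D\nu=wn$. The first marginal of $V'(y)\,d\sigma$ therefore has density
\[
wnV'+n\bigl(u\,\sH(\gamma nV')-\gamma\,\sH(unV')\bigr)=wnV'+n(w'-Mw)=w'n-wn' .
\]
The first marginal of $y\,d\sigma$ has density $(x-v)\nu$. Subtracting gives \eqref{grad}.
\end{proof}

\section{Entropy from the Jacobian}\label{s4}

The thermodynamics of \eqref{gge} is due to Spohn \cite{Sp1}, Doyon \cite{Doy}, and Guionnet--Memin \cite{GM}; see also \cite{GGKL}. We need it in a particular form, which has a short direct proof. Define
\[
\Sigma(\nu,\ell)=1+\log2-\int\nu\log\frac\nu\gamma\,dx,
\]
with the value $-\infty$ unless $\nu\ll\gamma\,dx$. Let $\bar n$ be a regular state, and mark its associated quantities by bars. Then \eqref{tba} gives
\begin{equation}\label{S}
\begin{split}
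\cS(\nu,\ell)&:=\int\bar V\,d\nu+2\bar P\ell+\log2-\Sigma(\nu,\ell)\\
&\phantom{:}=\int\Bigl(\nu\log\frac{\nu}{\bar n\gamma}-\nu+\bar n\gamma\Bigr)dx
\ \ge\ \bigl\|\sqrt\nu-\sqrt{\bar n\gamma}\,\bigr\|_2^2 .
\end{split}
\end{equation}
By Lemma~\ref{L3.1}, $\cS$ vanishes only at $(\bar\nu,\bar\ell)$.

Young's inequality gives $\cS\ge\int f\,d\nu+\int(1-e^f)\bar n\gamma$. Take $e^f=\eta e^{cx^2/2}$, with $c$ as in \eqref{reg} and $\eta$ so small that $\int(1-e^f)\bar n>0$. Since $\gamma(0)\ge0$ bounds $\ell$ from below by a logarithmic moment, we get
\begin{equation}\label{coer}
\int x^2\,d\nu+|\ell|\le C(1+\cS).
\end{equation}

Consider a nonperiodic $k\times k$ Jacobi matrix with characteristic polynomial $\Pi$, ordered eigenvalues $x_i$, and spectral weights $\rho_i$ at the first site. Then
\begin{gather}
\prod_{j<k}dr_j\prod_{j\le k}db_j=\frac{d\rho_1\cdots d\rho_{k-1}}{\rho_1\cdots\rho_k}\,dx_1\cdots dx_k,\label{jac}\\
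(a_1\cdots a_{k-1})^{-2}=\sum_i\rho_i^{-1}\,\Pi'(x_i)^{-2}.\label{corner}
\end{gather}
Formula \eqref{jac} is \cite[Theorem~7.1]{CS}, and goes back to \cite{DE}. For \eqref{corner}, note that the corner entry of the resolvent is $a_1\cdots a_{k-1}/\Pi$, and that the weights at the last site sum to $1$.

We write $\Ent$ for differential entropy in the variables $r,b$.

\begin{proposition}\label{P4.1}
Let $\sP^N$ be laws on the periodic lattices with
\begin{equation}\label{mom}
\sup_N N^{-1}\,\E\sum_j(b_j^2+a_j^2+|r_j|)<\infty,
\end{equation}
whose averages over translations converge locally to $\sP$. Then
\[
\limsup N^{-1}\Ent(\sP^N)\le\E_{\sP}\,\Sigma(\nu,\ell),
\]
where $(\nu,\ell)$ is taken in the spatially ergodic component.
\end{proposition}

\begin{proof}
Entropy is subadditive and concave, and it is upper semicontinuous under moment bounds. So the left side is at most the entropy per site of $\sP$. That is the average of the entropies per site of the ergodic components \cite[Ch.~15]{Geo}, so we may suppose $\sP$ is ergodic.

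Let $\omega=e^{-x^2+f}$ with $f$ bounded and continuous, and let
\[
\gamma_\delta(x)=\delta+\ell+\int\log\max(|x-y|,\delta)\,d\nu(y).
\]
The counting measures of the $k\times k$ truncations converge to $\nu$, together with their second moments. By \eqref{corner}, with probability tending to $1$,
\[
0\le\log\rho_i^{-1}\le2k\gamma_\delta(x_i)\ \text{ for all }i,\qquad
\frac1k\sum_i\log\omega(x_i)\ge\int\log\omega\,d\nu-\delta .
\]
Some $\rho_i$ is at least $1/k$. So, by \eqref{jac}, this event has volume at most
\[
\frac{k^2}{k!}\,\exp\Bigl(k\delta-k\int\log\omega\,d\nu\Bigr)\Bigl(\int\omega\,(1+2k\gamma_\delta)\,dx\Bigr)^k .
\]
Its complement contributes at most $o(k)$ to the entropy, because $k^{-1}\sum(b_j^2+|r_j|)$ is uniformly integrable. Let $k\to\infty$ and then $\delta\to0$. The entropy per site is at most $1+\log2+\log\int\omega\gamma-\int\log\omega\,d\nu$. By the variational formula for relative entropy, the infimum over $f$ is $\Sigma(\nu,\ell)$.
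\end{proof}

For a law $\sP^N$, set
\begin{equation}\label{EN}
\begin{split}
\cE_N&=-N^{-1}\Ent(\sP^N)+\E\Bigl[\int\bar V\,d\nu^N+2\bar P\ell^N\Bigr]+\log2\\
&=N^{-1}H(\sP^N|\,\sG^N_{\bar n})-N^{-1}\log Z_N+\log 2 .
\end{split}
\end{equation}

\begin{proposition}\label{P4.2}
{\rm(i)} If $\cE_N$ is bounded above, then \eqref{mom} holds and $\liminf\cE_N\ge0$.

{\rm(ii)} If $\cE_N\to0$, then $\nu^N\to\bar\nu$ in probability.

{\rm(iii)} $N^{-1}\log Z_N\to\log2$.
\end{proposition}

\begin{proof}
(i), (ii). We have $\bar V\ge cx^2-C$. Relative entropy with respect to the product measure \eqref{gge} with potential $cx^2/2$ and pressure $\bar P/2$ is nonnegative, and this gives \eqref{mom}. The negative part of $r_0$ is then uniformly integrable. Also, $\mu_0$ is weakly continuous under entrywise convergence to an essentially self-adjoint matrix. So along any locally convergent subsequence, Fatou's lemma and Proposition~\ref{P4.1} give $\liminf\cE_N\ge\E_\sP\,\cS\ge0$.

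If $\cE_N\to0$, almost every component of $\sP$ has $(\nu,\ell)=(\bar\nu,\bar\ell)$. Since $\nu^N$ is the average over translations of $k^{-1}\sum_{j=1}^k\mu_j$, (ii) follows on letting $N\to\infty$ and then $k\to\infty$.

(iii). Draw $x_1,\dots,x_N$ independently from $\bar\nu$, and fix a small $\delta>0$. With probability tending to $1$, we have $\max|x_i|\le\log N$ and
\[
\bar\ell+N^{-1}\log|\Pi'(x_i)|\ge\bar\gamma(x_i)-\delta\quad\text{for all }i .
\]
The second claim follows from a fourth moment bound conditional on $x_i$. For $i<N$, let $\rho_i$ range over $[e^{-2N(\bar\gamma(x_i)-\delta)},1/N]$. By \eqref{corner}, $(a_1\cdots a_{N-1})^{-2}\le Ne^{2N\bar\ell}$. Closing the ring with $a_N\in[1,2]$ changes $\Tr\bar V$ by $O(\log N)$. Now \eqref{jac} and the law of large numbers give, as $\delta\to0$,
\[
\liminf N^{-1}\log Z_N\ge\Sigma(\bar\nu,\bar\ell)-\int\bar V\,d\bar\nu-2\bar P\bar\ell=\log2 .
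\]
The opposite bound is (i) for $\sP^N=\sG^N_{\bar n}$.
\end{proof}

\section{Global Solutions of the Kinetic Equation}\label{s5}

This section proves Theorem~\ref{T1}. We begin with Schwartz solutions.

\begin{proposition}\label{P5.1}
For each regular initial state, \eqref{kin} has a global Schwartz solution, and $\gamma$ is bounded below by a positive constant independent of $\tau$. If $\int x^2d\nu_\tau$ is bounded, then $\{\nu_\tau\}_{\tau\ge0}$ is bounded in Schwartz space.
\end{proposition}

\begin{proof}
\emph{Local existence.} Let $\mathcal K_A$ be the set of probability densities with $\|\nu\|_{H^1}\le A$, $\int\jx^{20}d\nu\le A$, and $\gamma\ge1/A$. It is convex and compact in $L^1$. On it, $L^1$ convergence implies uniform convergence of $\gamma$. By Lemma~\ref{L3.1} and \eqref{Hm}, it also implies locally uniform convergence of $D$, $v$, and $\beta$.

Suppose $\nu_0\in\mathcal K_{A/2}$. Given a continuous curve in $\mathcal K_A$, freeze the coefficients of \eqref{fp} along it. This gives a linear, uniformly parabolic Fokker--Planck equation whose drift is the sum of a Lipschitz function and an $H^1$ function. Its solution from $\nu_0$ is a probability density. The $H^1$ norm and the twentieth moment grow at most by the factor $e^{C(A)\tau}$, and the time derivative is bounded in $H^{-1}_{\rm loc}$. So, for a time $\tau_0(A)$, we have a continuous compact map of $C([0,\tau_0];\mathcal K_A)$ into itself. Schauder's theorem gives a solution.

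Differentiate \eqref{fp} $m$ times, pair with $\nu^{(m)}$, and integrate by parts in the term containing $x-v$. By \eqref{ell} and \eqref{Hm},
\begin{equation}\label{en}
\frac d{d\tau}\|\nu\|_{H^m}^2+c\|\nu\|_{H^{m+1}}^2\le C(\|\nu\|_{H^{m-1}})\bigl(1+\|\nu\|_{H^m}^4\bigr),\qquad m\ge1 .
\end{equation}
Each step gives $\nu\in L^2_\tau H^{m+1}$. By \eqref{Hm}, the coefficients then have the regularity that the linear theory needs at the next step. All moments persist as well, so the solution is Schwartz. It remains to bound $A$ on finite time intervals.

\emph{Moments.} The measure $\sigma$ is positive with marginals $\nu$, and $|\Lambda x^{2m}|\le C(\jx^{2m}+\jy^{2m})$. By \eqref{weak}, each moment grows at most exponentially.

\emph{The lower bound on $\gamma$.} Let $p(z)=\ell+\int\log(z-y)\,d\nu(y)$. The double Stieltjes transform of $\sigma$ is the right side of \eqref{bez}. So \eqref{weak} gives $\partial_\tau p=hg'-gh'+zg-h$. On $\bbR$, by \eqref{hDg}, this reads
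\begin{equation}\label{hyp}
\partial_\tau p=D\Bigl(p''-\frac{(p')^2}{\Real p}-1\Bigr)+(x-v-D')\,p',\qquad p'=\gamma'-i\pi\nu .
\end{equation}
At a point $x_0$ where $\gamma$ takes its minimum $\gamma_*$, it follows that
\[
\partial_\tau\gamma\ge D\bigl(\pi^2\nu(x_0)^2/\gamma_*-1\bigr).
\]
The function $\gamma-\gamma_*$ is positive and harmonic in the upper half-plane, so $(\gamma(x_0+iy)-\gamma_*)/y$ decreases in $y$. Also, $\gamma(x_0+iy)\ge\ell+\log y$. Taking $y=e^{1-\ell+\gamma_*}$ gives $\pi\nu(x_0)\ge e^{\ell-1-\gamma_*}$. Hence $\gamma_*$ increases whenever it is below $\min(1,e^{2\ell-4})$.

\emph{The $L^2$ bound.} The constants in \eqref{ell} and \eqref{Lp} are now under control, and
\[
\frac d{d\tau}\|\nu\|_2^2+c\|\nu'\|_2^2\le\|\nu\|_2^2+C\|\nu\|_4^4 .
\]
Summing the Gagliardo--Nirenberg inequality over intervals of length $r$ gives
\[
\|\nu\|_4^4\le C\eta_r^2\|\nu'\|_2^2+Cr^{-3},\qquad \eta_r=\sup_x\nu([x,x+r]).
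\]
Because $\gamma\ge0$ and the second moment is bounded, $\eta_r\to0$ uniformly as $r\to0$. Together with Nash's inequality, this yields
\[
\frac d{d\tau}\|\nu\|_2^2+c\|\nu\|_{H^1}^2\le C .
\]
Applying Gronwall's inequality to \eqref{en} on unit time intervals now bounds every $H^m$ norm. So the solution is global.

If the second moment is bounded, these Sobolev bounds are uniform in $\tau$. Then $D'$ and $\beta$ are bounded, and $x(x-v)\ge\frac12x^2-C$. So \eqref{fp} bounds all moments uniformly.
\end{proof}

\begin{remark}
The expression $p''-(p')^2/\Real p$ is the covariant acceleration of the curve $p$ in the hyperbolic plane $\Real p>0$. So, in \eqref{hyp}, the noise acts as a weighted curve shortening flow.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{T1}]
We must prove \eqref{reg} for $\nu$ on a bounded time interval. Since $\nu$ and $v\nu$ are Schwartz, \eqref{fp} has the form $\partial_\tau\nu=D\nu''+E\nu'+F\nu$, where
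\[
|D^{(k)}|+|F^{(k)}|+\jx^{-1}|E^{(k)}|\le C_k\jx^{-k},\qquad xE\ge\tfrac12x^2-C .
\]
For small $c$, $e^{C\tau-cx^2}$ is a supersolution, and for large $M$, $e^{-C\tau-Mx^2}$ is a subsolution. So $\nu$ has two-sided Gaussian bounds. Write $\nu=C_0e^{-W^2}$ with $1\le W\le C\jx$.

We use Bernstein's method on $Q=W'$. With $W_1=2W-W^{-1}$,
\[
\partial_\tau Q=DQ''+(D'+E-2DW_1Q)Q'-D(2+W^{-2})Q^3-D'W_1Q^2+O(1+|Q|).
\]
Here $D'W_1$ is bounded. Let $\xi$ be a standard cutoff at scale $R\ge1$. At a positive maximum of $\xi^2Q^2$ attained after the initial time, $Q'=-Q\xi'/\xi$, and the equation gives
\[
cQ^4\le C\xi^{-1}(1+|Q|^3)+C\xi^{-2}Q^2 .
\]
So $\xi|Q|\le C$, independently of $R$. Thus $|\nu'|\le C\jx\nu$.

For $k\ge2$, let $\mathcal M=\partial_\tau-D\partial_x^2-(E+kD')\partial_x$. Then $\mathcal M\nu^{(k)}$ is a combination of $\nu,\dots,\nu^{(k)}$ with bounded coefficients. The gradient bound gives $|\mathcal M(\jx^k\nu)|\le C\jx^k\nu$. Comparing $\pm\nu^{(k)}$ with $Ce^{C\tau}\jx^k\nu$ proves \eqref{reg} by induction on $k$.
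\end{proof}

We record the consequences for $\phi_\tau=V_\tau-\frac12x^2$. From now on a dot means $\partial_\tau$. Locally uniformly in $\tau$,
\begin{equation}\label{Vb}
V\ge cx^2-C,\qquad |\phi|+|\dot\phi|\le C\jx^2,\qquad|\phi^{(k)}|\le C_k\jx^k\quad(k\ge1).
\end{equation}

\section{A Stability Estimate}\label{s6}

In this section, bars refer to the solution of Theorem~\ref{T1} at time $\tau$, and $\cS$ is given by \eqref{S}. For an admissible triple, put
\begin{equation}\label{F}
\begin{gathered}
\cF=\iint k\,d\sigma+\int\dot{\bar\phi}\,d\nu+2\dot{\bar P}\ell,\\
k(x,y)=\bar\phi'(x)\bar\phi'(y)-\Lambda\bar\phi(x,y).
\end{gathered}
\end{equation}
This will bound the rate of production of relative entropy. By \eqref{Vb}, $|k|\le C(\jx^2+\jy^2)$, and the derivatives of $k$ are polynomially bounded.

\begin{proposition}\label{P6.1}
We have $|\cF|\le C\cS$ for all admissible triples, with $C$ locally uniform in $\tau$.
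\end{proposition}

\begin{proof}
By \eqref{coer}, we may suppose $\cS$ is small. Then $\int x^2d\nu$ and $\ell$ are bounded, \eqref{vlin} holds uniformly, and $\gamma\le C\log(2+|x|)$. Below, $m$ is an exponent that may change from line to line.

\emph{Step 1: the density.} By \eqref{S} and the Schwarz inequality, $\|\jx(\nu-\bar n\gamma)\|_1\le C\sqrt\cS$. Lemma~\ref{L3.1} then gives
\begin{equation}\label{dnu}
\|\jx(\nu-\bar\nu)\|_1+|\ell-\bar\ell|\le C\sqrt\cS .
\end{equation}
Take $c$ from \eqref{reg} and $C_0$ large, and let
\[
B=\{\nu>C_0e^{-cx^2/2}\}\cup\{\gamma<\bar\gamma/2\}.
\]
On the first set, the integrand of $\cS$ is at least a positive constant times $\jx^2\nu$. On the second, \eqref{dnu} forces $\log_-|\cdot|*|\nu-\bar\nu|$ to exceed a positive constant. That convolution has $L^2$ norm $O(\sqrt\cS)$, so the second set has Lebesgue measure $O(\cS)$.

Put $\nu_1=\nu1_{B^c}$, $\nu_2=\nu1_B$, and $\chi=\nu_1-\bar\nu$. We claim that, for every $m$,
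\begin{equation}\label{split}
\int\jx^2\,d\nu_2\le C\cS,\qquad\|\jx^m\chi\|_1\le C_m\sqrt\cS .
\end{equation}
The first bound follows from the last paragraph. For the second, write $\chi=(\nu_1-\bar n\gamma)+\bar n(\gamma-\bar\gamma)$. Both $\nu_1$ and $\bar n\gamma$ have Gaussian tails, and their square roots differ by $O(\sqrt\cS)$ in $L^2$. The last term is controlled by \eqref{dnu}.

\emph{Step 2: the velocity.} Let $L=\ell+\log|x-y|$ and
\[
\cA f(x)=\int L\,(f(x)-f(y))\,d\nu_1(y).
\]
This operator is symmetric in $L^2(\nu_1)$ and annihilates constants. On $B^c$,
\[
\int L\,d\nu_1(y)\ge\bar\gamma/2-C\cS\log(2+|x|)\ge c'>0 .
\]
So $\int f\cA f\,d\nu_1\ge c'\int f^2d\nu_1$ for polynomially bounded $f$ with $\int f\,d\nu_1=0$.

Let $e=v-\bar v$ and $k_0=(x-y)-\bar L\,(\bar v(x)-\bar v(y))$. The kernel $k_0$ is continuous and polynomially bounded. Subtracting the two versions of \eqref{vel} gives
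\begin{equation}\label{Ae}
\cA e=\varrho+O_{L^2(\nu_1)}(\cS),\qquad
\varrho(x)=\int k_0(x,y)\chi(y)\,dy-(\ell-\bar\ell)\,\bar v(x).
\end{equation}
Indeed, one omitted term is bilinear in $\chi$ and $\ell-\bar\ell$. The other is the contribution of $\nu_2$ to \eqref{vel}. By \eqref{vlin}, it is at most $C\jx^2(\cS+\log_-|\cdot|*\nu_2)$, and $\jx^4\nu_1$ is bounded.

Now $|\varrho|\le C\sqrt\cS\jx^m$, and $\int e\,d\nu_1=-\int v\,d\nu_2-\int\bar v\chi=O(\sqrt\cS)$. Therefore
\begin{equation}\label{dv}
\|e\|_{L^2(\nu_1)}\le C\sqrt\cS .
\end{equation}

\emph{Step 3: expansion of $\cF$.} Write
\[
k(x,y)=\tfrac12\bigl(k(x,x)+k(y,y)\bigr)+(x-y)\kappa(x,y).
\]
The kernel $\kappa$ is smooth and antisymmetric, with polynomially bounded derivatives, and $|\kappa|\le C\jx^m\jy$. Consider $\iint(x-y)\kappa\,d\sigma$. The set $B\times B$ contributes $O(\cS)$, because the integrand grows at most quadratically and $\sigma\ge0$ has marginals $\nu$. The sets $B^c\times B$ and $B\times B^c$ contribute $O(\cS)$, by \eqref{sig}, \eqref{vlin}, and \eqref{split}. By \eqref{split} and \eqref{dv}, the rest is
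\[
\iint\kappa\,(\bar v(x)-\bar v(y))\,d\nu_1d\nu_1+\int fe\,d\nu_1+O(\cS),\qquad f=2\int\kappa(\cdot,y)\,d\bar\nu(y).
\]
The first term is affine in $\chi$, up to $O(\cS)$.

For the second term, note that $\int f\,d\bar\nu=0$. Let $\theta$ solve \eqref{Aop} for the barred state. Both $\theta$ and $\theta'$ are polynomially bounded, so $|\cA\theta-f|\le C\sqrt\cS\jx^m$. By \eqref{dv} and \eqref{Ae},
\[
\int fe\,d\nu_1=\int\theta\,\cA e\,d\nu_1+O(\cS)=\int\theta\varrho\,d\bar\nu+O(\cS).
\]
The remaining integrands in $\cF$ grow at most quadratically, so there we may replace $\nu$ by $\nu_1$. Altogether,
\begin{equation}\label{exp}
\cF=F_0+F_1(\ell-\bar\ell)+\int F_2\,\chi\,dx+O(\cS).
\end{equation}
Here the constants $F_0,F_1$ and the continuous, polynomially bounded function $F_2$ depend only on $\tau$.

\emph{Step 4: the affine part.} Consider the regular states with $(\nu,\ell)=(\bar\nu+t\xi,\bar\ell+t\lambda)$, where $\xi\in C_c^\infty$, $\int\xi=0$, and $t$ is small. For them, $B$ is empty and $\cS=O(t^2)$. By \eqref{grad} and \eqref{tba},
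\[
\cF=\iint\bar\phi'(x)\,(\bar V-V)'(y)\,d\sigma-\int\dot{\bar n}\,\gamma\,\frac{n-\bar n}{\bar n}\,dx .
\]
This vanishes at $t=0$. Let $\delta n$ and $\delta V=-\delta n/\bar n+U\delta n$ be the derivatives at $t=0$. By \eqref{grad} and \eqref{weak}, the first term has derivative
\[
-\int\delta V\,\dot{\bar\nu}\,dx=\int\frac{\delta n}{\bar n}\,(\dot{\bar\nu}-\bar n\dot{\bar\gamma})\,dx=\int\frac{\delta n}{\bar n}\,\dot{\bar n}\,\bar\gamma\,dx .
\]
This cancels the derivative of the second term. So $F_0=F_1=0$, and $F_2$ is constant. In general, $\int\chi=-\nu(B)=O(\cS)$, and \eqref{exp} gives the result.
\end{proof}

\section{The Kinetic Limit}\label{s7}

We can now prove \eqref{main} and the convergence of $\nu^N$. Let $\cE_N(\tau)$ be \eqref{EN} for the law $\sP^N_\tau$ and the state $n_\tau$. By Proposition~\ref{P4.2}, $\cE_N(0)\to0$, and it suffices to show that $\cE_N(\tau)\to0$.

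The bound \eqref{mom} holds at $\tau=0$. It persists on bounded intervals, because $\ell^N$ is conserved and $\cL\Tr J^2\le2N$. With $k_s$ as in \eqref{F}, let
\[
\cF_N(s)=\E_{\sP^N_s}\Bigl[\frac1N\sum_j\iint k_s\,d\mu_j\,d\mu_j+\int\dot\phi_s\,d\nu^N+2\dot P_s\ell^N\Bigr].
\]
By \eqref{Vb}, $\cF_N$ is bounded on bounded intervals, uniformly in $N$.

\begin{lemma}\label{L7.1}
$\cE_N(\tau)\le\cE_N(0)+\int_0^\tau\cF_N(s)\,ds$.
\end{lemma}

\begin{proof}
Let $\sG$ be a thermal measure at temperature $1$, and let $X_s$ be the configuration at time $s/\varepsilon$. The measure $\sG$ is invariant. Under it, reversing time reverses the Toda vector field and preserves $\cL$. The Toda vector field annihilates $\Psi_s=\Tr\phi_s(J)$. Put
\[
M=\exp\Bigl(\Psi_\tau(X_\tau)-\Psi_0(X_0)-\int_0^\tau\bigl(|\nabla_b\Psi_s|^2-\cL\Psi_s+\dot\Psi_s\bigr)(X_s)\,ds\Bigr).
\]
This is the final value of an exponential local martingale of the reversed process. So $\E_{\sG}[M\,|\,X_\tau]\le1$. With $f_s=d\sP_s^N/d\sG$, it follows that $\E[Mf_\tau(X_\tau)/f_0(X_0)]\le1$ for the process started from $\sP_0^N$. Jensen's inequality gives
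\[
H(\sP_\tau^N|\,\sG)-H(\sP_0^N|\,\sG)+\E\log M\le0 .
\]
Now use \eqref{ito}, the formula $\partial_{b_j}\Psi_s=\int\phi_s'\,d\mu_j$, and the conservation of $\ell^N$.
\end{proof}

\begin{lemma}\label{L7.2}
For each $\tau_1$ there is a $C$ such that, for $0<\tau\le\tau_1$,
\[
\liminf_{N\to\infty}\int_0^\tau\bigl(C\cE_N(s)-\cF_N(s)\bigr)\,ds\ge0 .
\]
\end{lemma}

\begin{proof}
Choose $s$ uniformly in $[0,\tau]$ and a site uniformly in $\bbZ/N\bbZ$. View the path from that site and from the time $s/\varepsilon_N$. By \eqref{mom}, $r_j(0)$ is bounded in $L^1$ and $\dot r_j$ in $L^2$. So the $r_j$ are tight as continuous paths, and by \eqref{sde} so are the $b_j$.

Pass to a subsequence along which the $\liminf$ is attained and the pair $(s,\text{path})$ converges in law. Since $\varepsilon_N\to0$, the limit path solves the Toda equations on $\bbZ$. A time shift by $t$ changes $s$ only by $\varepsilon_Nt$. So, given $s$, the limit law is invariant under space-time shifts. By Theorem~\ref{T3}, almost every ergodic component yields an admissible triple with $\E[\mu_0\otimes\mu_0]=\sigma$.

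Apart from the entropy and a constant, $\tau^{-1}\int_0^\tau(C\cE_N-\cF_N)\,ds$ is the expectation of
\[
\iint\Bigl(\tfrac C2\bigl(V_s(x)+V_s(y)\bigr)-k_s(x,y)-\dot\phi_s(x)\Bigr)d\mu_0\,d\mu_0+(CP_s-\dot P_s)\,r_0 .
\]
For large $C$, the kernel is bounded below, by \eqref{Vb}, and the coefficient of $r_0$ is positive. So Fatou's lemma applies, as in Proposition~\ref{P4.2}. For the entropy, use concavity and apply Proposition~\ref{P4.1} to $\tau^{-1}\int_0^\tau\sP_s^N\,ds$. The $\liminf$ is thus at least $\tau\,\E[C\cS-\cF]$, where the expectation is over $s$ and the ergodic component. By Proposition~\ref{P6.1}, this is nonnegative for large $C$.
\end{proof}

Let $e(\tau)=\limsup\cE_N(\tau)$. By Lemma~\ref{L7.1}, the $\cE_N$ are locally bounded above, uniformly in $N$. By Proposition~\ref{P4.2}, $\liminf\cE_N(\tau)\ge0$. The two lemmas and Fatou's lemma give $e(\tau)\le C\int_0^\tau e(s)\,ds$. Hence $e\equiv0$. This proves all of Theorem~\ref{T2} except its last sentence.

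The argument of Lemma~\ref{L7.2}, applied to $\cE_N$ alone, now gives $\E\cS=0$. So, for a.e.\ $s$, some stationary law has parameters $(\nu_s,\ell)$. In particular, $\sigma_s=\E[\mu_0\otimes\mu_0]$ is a positive semidefinite kernel. By continuity, this holds for all $s$.

\section{Application 1: Approach to Equilibrium}\label{s8}

We turn to the last assertion of Theorem~\ref{T2}. By \eqref{weak} and \eqref{grad},
\begin{equation}\label{Hthm}
\frac d{d\tau}\Bigl(\tfrac12\int x^2d\nu_\tau-\Sigma(\nu_\tau,\ell)\Bigr)=-\iint\phi_\tau'(x)\phi_\tau'(y)\,d\sigma_\tau\le0 .
\end{equation}
Up to a constant, the quantity in parentheses is $\cS$ for a thermal reference state at temperature $1$. So it is bounded below, and \eqref{coer} bounds the second moment. By Proposition~\ref{P5.1}, the orbit is precompact in Schwartz space.

Choose times tending to infinity along which the right side of \eqref{Hthm} tends to $0$ and $\nu_\tau$ converges to some $\nu$. By \eqref{grad} and the Schwarz inequality for $\sigma_\tau$, the limit satisfies $\iint\Lambda f\,d\sigma=0$ for all $f$. That is, $D\nu'+(x-v+\beta)\nu=0$. This equation and \eqref{ell} show that the limit is a regular state.

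\begin{proposition}\label{P8.1}
A stationary regular state has $\phi'=0$.
\end{proposition}

\begin{proof}
Let $F$ and $F_1$ be the Stieltjes transforms of $\phi'\nu$ and $\phi'v\nu$, with the sign convention of \eqref{gh}. By \eqref{grad}, stationarity says that $vF-F_1=-D\phi'$ on $\bbR$. By \eqref{hDg},
\[
hF-gF_1=D\,(F-\phi'g)\quad\text{on }\bbR .
\]
The right side is real. The left side is analytic in the upper half-plane and vanishes at infinity. So both vanish, and $F=\phi'g$ and $F_1=\phi'h$ on $\bbR$. The function $F/g$ is bounded, analytic, and real on $\bbR$, so $\phi'$ is constant. Since $F_1\to0$ and $h\to1$ at infinity, the constant is $0$.
\end{proof}

Thus the limit is thermal at temperature $1$. Its pressure is fixed by $2\ell=-\Gamma'(P)/\Gamma(P)$. Take it as the reference state in \eqref{S}. Then $\cS(\nu_\tau,\ell)$ decreases to $0$, so the orbit has no other limit point. This completes the proof of Theorem~\ref{T2}.

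\section{Application 2: A Change of Temperature}\label{s9}

In thermal equilibrium at temperature $T$ and pressure $P$, all variables are independent. The $b_j$ are centered Gaussians of variance $T$, and the $a_j^2/T$ have the Gamma distribution of shape $P$. The equation
\[
-\log n+Un=\frac{x^2}{2T}+\text{const},\qquad\int n\,dx=2P
\]
is solved by a multiple of the rescaled equilibrium density of the high temperature Gaussian $\beta$-ensemble \cite{ABG,Sp1}. That density is Schwartz, and the equation then implies \eqref{reg}. So thermal states are regular, and Theorem~\ref{T2} applies to them for all $T,P>0$.

\begin{theorem}\label{T9.1}
Start from thermal equilibrium with $T\ne1$. For all small $\tau>0$, $(\nu_\tau,\ell)$ is not a thermal state.
\end{theorem}

\begin{proof}
Let $m_k=\int x^kd\nu$ and $\psi=\Gamma'/\Gamma$. In a thermal state,
\[
m_2=T(1+2P),\qquad m_4=T^2(3+10P+6P^2),\qquad 2\ell=-\log T-\psi(P).
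\]
Put $y=1/\psi'(P)$, and note that $y<P$. At fixed $\ell$, the thermal states form a graph in the $(m_2,m_4)$ plane, with slope
\begin{equation}\label{slope}
T\,\frac{6+20P+12P^2-(10+12P)y}{1+2P-2y}.
\end{equation}
The product measure is invariant under the periodic Toda flow. As in Section~\ref{s7}, it therefore extends to a stationary law on $\bbZ$, and Theorem~\ref{T3} applies. So we may evaluate \eqref{weak} at $\tau=0$ by averaging \eqref{ito} in the product measure. This gives
\[
\dot m_2=2(1-T),\qquad \dot m_4=T(1-T)(12+16P).
\]
The ratio $\dot m_4/\dot m_2=T(6+8P)$ equals \eqref{slope} only if $\psi'(P)=P^{-1}+\frac12P^{-2}$. But $\psi'(P)=\sum_{j\ge0}(P+j)^{-2}$ is strictly larger than this, by convexity and the trapezoid rule. So the solution leaves the thermal curve transversally.
\end{proof}

Thus, however weak the coupling, the relaxation cannot be described by a time-dependent temperature.

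\end{document}
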